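\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\wM}{\widetilde{M}}

\title{$\bZ/2$-harmonic $1$-forms with prescribed branch locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a closed oriented manifold of dimension at least three, we determine which smooth branch loci and which twisted cohomology classes are realized by a $\bZ/2$-harmonic $1$-form for some Riemannian metric. The only condition is that the class be nonzero. We also decide when the form can be chosen nondegenerate. In particular, such forms exist on the three-sphere, and a link in $S^3$ is a branch locus if and only if its determinant vanishes. Moreover, every metric acquires a nondegenerate form after a modification inside an arbitrarily small ball.
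\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{A question about the three-sphere}
The real part of the square root of a holomorphic quadratic differential is a harmonic $1$-form defined up to sign. Its counterpart on a Riemannian manifold is called a $\bZ/2$-harmonic $1$-form. Taubes \cite{Tau} found these forms as limits of divergent sequences of flat $\mathrm{PSL}_2(\mathbb{C})$-connections on $3$-manifolds. They also govern branched deformations of special Lagrangian submanifolds \cite{He1}.

Hodge theory does not produce them. The $L^2$-harmonic representative of a twisted cohomology class usually blows up like $r^{-1/2}$ along the branch locus, whereas a $\bZ/2$-harmonic form has to vanish there. Hence one asks which manifolds, branch loci and classes occur for \emph{some} metric.

The test case is $S^3$. There are no holomorphic quadratic differentials on $S^2$, the Bochner formula excludes metrics of positive Ricci curvature, and $S^3$ has no nontrivial flat connections. He--Wentworth--Zhang \cite{HWZ} relate $\bZ/2$-harmonic forms to equivariant harmonic maps to $\bR$-trees. They prove nonexistence on simply connected manifolds under additional hypotheses on the associated foliation. All this points to the expectation that $S^3$ carries no such form for any metric.

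We show that this expectation is false, and we answer the general question for smooth branch loci in every dimension $n\geq 3$.

\subsection{Intrinsic harmonicity}
The question has a classical single-valued version. Calabi \cite{Cal} proved that a closed $1$-form with nondegenerate zeros is harmonic for some metric if and only if every regular point lies on a loop along which the form is positive. See also \cite{FKL, Hon}.

His argument applies to two-valued forms. Our main task is to construct a form which satisfies his condition, lies in a given class, and vanishes along a given branch locus. In the double cover, the primitive of a generic form has one positive and one negative sector around the branch locus. The primitive of a nondegenerate $\bZ/2$-harmonic form has three of each. On a surface, the extra sectors enclose local extrema. In dimension at least three, the sectors of the same sign can be joined by disjoint tubes, and then the extrema can be cancelled.

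\begin{remark}[Earlier constructions]
He \cite{He2} obtained nondegenerate examples on rational homology spheres from symmetry, and He--Parker \cite{HP} obtained examples by gluing. Existence on Haken manifolds for every metric is proved in \cite{HWZ}, without control of the branch locus. Salm \cite{Sal} constructed examples by modifying the metric near a link. Among these works, his is the closest to ours in its aim.
\end{remark}

\begin{remark}[Borrowed ideas]
Section 4 is Calabi's argument in a relative form. To our knowledge, a two-valued version has also been used by Chen--He--Yan \cite{CHY} to perform surgery on existing $\bZ/2$-harmonic forms. The Euclidean model in Section 10, and the idea of inserting it at an ordinary zero, are found in the work of Yan \cite{Yan}. We include proofs of the versions we need.
\end{remark}

\subsection{The objects}
Throughout, $M$ is a closed connected oriented manifold of dimension $n\geq 3$, and all metrics on $M$ are smooth. A \emph{branch datum} consists of
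\begin{enumerate}
\item a nonempty closed smooth submanifold $\Sigma\subset M$ of codimension two, and
\item a Euclidean real line bundle $\cI$ on $M\setminus\Sigma$ with monodromy $-1$ along every meridian of $\Sigma$.
\end{enumerate}
Given a metric, a \emph{$\bZ/2$-harmonic $1$-form} is an $\cI$-valued $1$-form $v\not\equiv 0$ on $M\setminus\Sigma$ such that
\begin{enumerate}
\item $dv=0$ and $d{*v}=0$,
\item $|v|$ extends by zero to a H\"older continuous function on $M$, and $\nabla v\in L^2$.
\end{enumerate}
Following Donaldson \cite{Don}, we call $v$ \emph{nondegenerate} if its primitive near $\Sigma$ has leading term $\mathrm{Re}(Bz^{3/2})$ with $B$ nowhere zero. Here $z$ is a local complex normal coordinate. Globally, the leading term is a section of a real rank two bundle $E\to\Sigma$, described in Section 2. The zeros of $v$ in $M\setminus\Sigma$ are called \emph{ordinary zeros}.

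\subsection{Main results}
\begin{theorem}\label{main}
Let $(\Sigma,\cI)$ be a branch datum and let $a\in H^1(M\setminus\Sigma;\cI)$.
\begin{enumerate}
\item The class $a$ is represented by a $\bZ/2$-harmonic $1$-form for some metric if and only if $a\neq 0$.
\item It is represented by a nondegenerate one for some metric if and only if $a\neq 0$ and $E$ has a nowhere vanishing section. The condition on $E$ always holds when $n=3$.
\end{enumerate}
\end{theorem}

The class need not be rational, and the branch locus is not moved.

\begin{corollary}\label{links}
A nonempty link in $S^3$ is the branch locus of a $\bZ/2$-harmonic $1$-form for some metric if and only if its determinant is zero. In that case the form can be chosen nondegenerate. In particular, the two-component unlink occurs.
\end{corollary}

The necessity of the determinant condition was observed by Haydys \cite{Hay}.

Our second theorem says that existence can be arranged by a local change of any metric.

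\begin{theorem}\label{ball}
Let $g_0$ be a metric on $M$ and let $D\subset M$ be an open ball. There is a metric equal to $g_0$ outside $D$ which carries a nondegenerate $\bZ/2$-harmonic $1$-form branched along two $(n-2)$-spheres in $D$.
\end{theorem}

Nondegenerate forms with co-oriented branch locus persist under small smooth changes of the metric, the branch locus being allowed to move \cite{Don}. Hence every $M$ has a nonempty open set of metrics carrying them.

In dimension three, the ordinary zeros can be removed as well.

\begin{theorem}\label{nozero}
Let $n=3$ and $H^1(M\setminus\Sigma;\cI)\neq 0$. For some metric, there is a nondegenerate $\bZ/2$-harmonic $1$-form without ordinary zeros whose branch locus is the split union of $\Sigma$ and a possibly empty unlink. In particular, some metric on $S^3$ carries such a form whose entire zero set is an unlink.
\end{theorem}

We make no claim about existence for a metric which is prescribed everywhere.

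The paper is arranged as follows. Section 2 treats the branched double cover and the necessary conditions. Sections 3 and 4 concern positive paths and Calabi's argument. Section 5 gives harmonic models along $\Sigma$, and Section 6 gives a smooth representative of $a$ with a recurrent flow. Section 7, which is the main step, inserts the former into the latter. We prove Theorem \ref{main} in Section 8, Theorem \ref{ball} in Section 9, and Theorem \ref{nozero} in Section 10. Section 11 compares the examples with harmonic maps to trees.

\section{Topology of the branched double cover}

\subsection{Odd forms}
Let $\wM\to M$ be the double cover branched along $\Sigma$ determined by $\cI$. It is closed, connected and oriented, and its deck involution $\tau$ preserves the orientation. We identify $\Sigma$ with the fixed set of $\tau$.

Let $L$ and $N$ be the normal bundles of $\Sigma$ in $\wM$ and $M$. We fix Euclidean structures and tubular neighborhoods in which the covering map is the fiberwise squaring map $L\to N$, $w\mapsto z=w^2$.

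A form $\alpha$ is \emph{odd} if $\tau^*\alpha=-\alpha$. We identify $\cI$-valued forms on $M\setminus\Sigma$ with odd forms on $\wM\setminus\Sigma$.

\begin{definition}
The bundle $E\to\Sigma$ has as its fiber at $x$ the space of real harmonic homogeneous cubic polynomials on $L_x$.
\end{definition}

These polynomials are the functions $\mathrm{Re}(Bw^3)=\mathrm{Re}(Bz^{3/2})$. The isomorphism class of $E$ does not depend on the Euclidean structure. If $n=3$, then $E$ is an orientable bundle over a union of circles, hence trivial.

\begin{lemma}\label{odd}
Let $T\subset\wM$ be an invariant tubular neighborhood of $\Sigma$. Every closed odd form on $T$, or on $T\setminus\Sigma$, has an odd primitive. Consequently $H^1(M\setminus\Sigma;\cI)$ is the odd part of $H^1(\wM;\bR)$.
\end{lemma}
\begin{proof}
The tube $T$ retracts equivariantly onto $\Sigma$, where $\tau$ is the identity. The punctured tube retracts onto a circle bundle over $\Sigma$, and $\tau$ acts trivially on the cohomology of each fiber. So the odd cohomology vanishes in both cases. The last assertion follows from the Mayer--Vietoris sequence.
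\end{proof}

\subsection{The necessary condition}
\begin{lemma}\label{necessary}
A $\bZ/2$-harmonic $1$-form has nonzero cohomology class.
\end{lemma}
\begin{proof}
Suppose $v=du$ with $u$ odd, and let $r$ be the distance to $\Sigma$ in $M$. The number $2u(x)=u(x)-u(\tau x)$ is the integral of the bounded form $v$ along a lifted meridian. Thus $u=O(r)$. By Stokes' theorem,
\[
\int_M|v|^2=\pm\lim_{\epsilon\to0}\int_{r=\epsilon}u\,{*v}=0,
\]
which is a contradiction.
\end{proof}

\section{Positive paths}
Let $v$ be a closed odd $1$-form on $\wM\setminus\Sigma$. A point of $\wM\setminus\Sigma$ is \emph{regular} if $v$ does not vanish there.

\begin{definition}
A piecewise smooth path $\gamma$ in $\wM\setminus\Sigma$ is \emph{positive} if $v(\gamma')>0$ for all one-sided derivatives. We write $x\prec y$ if there is a positive path from $x$ to $y$. We write $x\preceq y$ if $x\prec y$ or $x=y$.
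\end{definition}

The relation $\prec$ is transitive, and $\tau$ reverses it.

\begin{lemma}\label{slide}
\begin{enumerate}
\item Suppose $y$ and $y'$ are joined by a path of regular points tangent to $\ker v$. Then $x\prec y$ implies $x\prec y'$, and $y\prec x$ implies $y'\prec x$.
\item Let $U$ be a connected open set of regular points on which $v=dh$. Suppose the level sets of $h$ in $U$ are connected. If $x,y\in U$ and $h(x)<h(y)$, there is a positive path from $x$ to $y$ inside $U$.
\end{enumerate}
\end{lemma}
\begin{proof}
A regular point has a convex coordinate neighborhood in which $v=dx_1$. Every segment in it along which $x_1$ increases is positive. So the last or first portion of a positive path can be redirected to any point of the same level in this neighborhood. Covering the path from $y$ to $y'$ by such neighborhoods gives the first assertion.

For the second, apply the first inside $U$. The set of levels which can be reached from $x$ is nonempty, open and closed in the interval $h(U)\cap(h(x),\infty)$.
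\end{proof}

\section{Construction of metrics}
In this section, $v$ is a closed $\cI$-valued $1$-form. We fix a compact set $C\subset M$ containing $\Sigma$ and all zeros of $v$, and a metric $g_C$ defined near $C$.

\subsection{Linear algebra}
\begin{lemma}\label{metric}
Let $\psi$ be an $\cI$-valued $(n-1)$-form such that $\psi=*_{g_C}v$ near $C$ and $v\wedge\psi>0$ on $M\setminus C$. Then $\psi=*_gv$ for a metric $g$ on $M$ which equals $g_C$ near $C$.
\end{lemma}
\begin{proof}
Fix a volume form $\mu$ and write $\psi=\iota_\xi\mu$. Then $v(\xi)>0$ outside $C$. To a metric $g$, associate the positive definite tensor
\[
\sigma_g=(\mathrm{vol}_g/\mu)\,g^{-1}\in\mathrm{Sym}^2TM.
\]
The equation $*_gv=\psi$ reads $\sigma_gv=\xi$. Since $\sigma_{cg}=c^{n/2-1}\sigma_g$ and $n\neq2$, every smooth positive definite tensor is $\sigma_g$ for a unique metric $g$.

On $M\setminus C$, choose a positive definite section $\sigma'$ of $\mathrm{Sym}^2(\ker v)$. The tensor
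\[
\frac{\xi\otimes\xi}{v(\xi)}+\sigma'
\]
is single-valued and positive definite, and it sends $v$ to $\xi$. These conditions are convex, so we can glue this tensor to $\sigma_{g_C}$ by a partition of unity.
\end{proof}

\subsection{Calabi's criterion}
\begin{proposition}\label{calabi}
Assume the following.
\begin{enumerate}
\item There is a closed $\cI$-valued $(n-1)$-form $\psi_0$ on $M\setminus\Sigma$ equal to $*_{g_C}v$ near $C$.
\item Every point of $\wM$ over $M\setminus C$ lies on a positive loop which stays over $M\setminus C$.
\end{enumerate}
Then $d{*_gv}=0$ for a metric $g$ on $M$ which equals $g_C$ near $C$.
\end{proposition}
\begin{proof}
Let $x$ lie over $M\setminus C$. A positive loop through $x$ can be made smooth and, since $n\geq3$, embedded. It has a neighborhood $S^1\times D^{n-1}$ over $M\setminus C$ in which all the circles $S^1\times\{p\}$ are positive. Pull back a suitably oriented bump form from $D^{n-1}$. This gives a closed form $\theta$ with $v\wedge\theta\geq0$ everywhere and $v\wedge\theta>0$ at $x$. The odd form $\theta-\tau^*\theta$ has the same properties, because $v\wedge(-\tau^*\theta)=\tau^*(v\wedge\theta)$.

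Let $U$ be an open neighborhood of $C$ on which $\psi_0=*_{g_C}v$. By compactness, a finite sum $\Theta$ of the odd forms above satisfies $v\wedge\Theta>0$ on $M\setminus U$. For large $\lambda$, the closed form $\psi_0+\lambda\Theta$ satisfies the assumptions of Lemma \ref{metric}.
\end{proof}

\section{Harmonic models along the branch locus}
Choose a metric on $\Sigma$ and an orthogonal connection on $L$. The latter induces connections on $N$ and $E$. Give the total space of $N$ the associated connection metric. It is smooth, and $N\to\Sigma$ is a Riemannian submersion with flat totally geodesic fibers. We regard it as a metric near $\Sigma$ in $M$, and we set $r=|z|$.

\begin{lemma}\label{model}
There is an $\cI$-valued harmonic function $u$ on a punctured neighborhood of $\Sigma$, without critical points, such that
\[
|u|=O(r^{3/2}),\qquad |du|=O(r^{1/2}),\qquad |\nabla du|=O(r^{-1/2}).
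\]
If $E$ has a nowhere vanishing section, we can take $du$ to be nondegenerate.
\end{lemma}
\begin{proof}
Finite sums of eigensections of the connection Laplacian are $C^1$-dense in the smooth sections of $E$. Hence we can choose a section transverse to zero of the form
\[
B=\sum_jB_j,\qquad \nabla^*\nabla B_j=\lambda_jB_j.
\]
We choose it nowhere vanishing if this is possible. Let $F_j$ be the entire even solution of
\[
F_j''+\frac4rF_j'=\lambda_jF_j,\qquad F_j(0)=1,
\]
and set $u=\sum_jF_j(r)B_j(w)$.

The Laplacian $\mathrm{div}\,\mathrm{grad}$ of the connection metric is the sum of its vertical and horizontal parts. They multiply the $j$-th summand by $\lambda_j$ and $-\lambda_j$ respectively. So $u$ is harmonic.

We have $u=r^{3/2}(b+O(r^2))$, where $b$ is the function defined by $B$ on the unit circle bundle of $L$. This expansion can be differentiated, which gives the estimates.

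Zero is a regular value of $b$. Indeed, over a point with $B\neq0$ its zeros are simple along the circle, and over a zero of $B$ it has a nonzero derivative along $\Sigma$ by transversality. For small $r$, the derivative of $u$ tangent to the circle bundle is therefore nonzero near $\{b=0\}$. Away from this set, the radial derivative is nonzero.
\end{proof}

The estimates imply that $|du|$ is H\"older continuous up to $\Sigma$ and that $\nabla du\in L^2$.

\section{A recurrent representative}
Fix a nonzero odd class $a\in H^1(\wM;\bR)$. We first represent it by a form which is smooth on $\wM$ but need not vanish along $\Sigma$.

\begin{lemma}\label{start}
There are a smooth odd representative $v_0$ of $a$, a smooth vector field $\xi$ on $\wM$, and a closed invariant tube $T$ around $\Sigma$ with the following properties.
\begin{enumerate}
\item The flow of $\xi$ preserves a smooth volume form, and $\tau_*\xi=-\xi$.
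\item The zeros of $\xi$ and $v_0$ coincide, and $v_0(\xi)>0$ elsewhere.
\item The zeros of $v_0$ outside $\Sigma$ are nondegenerate.
\item If $f$ is the odd primitive of $v_0$ near $T$, then $0$ is a regular value of $f|_{\partial T}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take a $\tau$-invariant metric on $\wM$, and let $v_1$ be the harmonic representative of $a$. It is odd and not identically zero. Choose a small closed ball $K$ on which $v_1\neq0$ and such that $K\cap\tau K=\emptyset$. Choose $T$ disjoint from $K$.

For a smooth $(n-1)$-form $\beta$ supported in $K$, let $\phi_\beta$ be the odd solution of
\[
d{*d\phi_\beta}=d(\beta-\tau^*\beta).
\]
Define
\[
v_0=v_1+d\phi_\beta,\qquad \iota_\xi\mathrm{vol}=*v_0-(\beta-\tau^*\beta).
\]
The last form is closed and odd, which gives the first property. The second holds for small $\beta$.

Let $x\notin\Sigma\cup K\cup\tau K$. We claim that $\beta\mapsto(\phi_\beta(x),d\phi_\beta(x))$ is surjective. Otherwise, a nonzero distribution $\ell$ of order at most one, supported at $x$, annihilates every $\phi_\beta$. Let $G$ be the odd solution of $\Delta G=\ell-\tau_*\ell$. Integration by parts gives $\int dG\wedge\beta=0$ for all $\beta$, so $G$ is constant on $K$.

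By unique continuation and oddness, $G$ vanishes on the connected set $\wM\setminus\{x,\tau x\}$. Since $x\neq\tau x$, it is a nonzero distribution with finite support. Its Laplacian then has order at least two, a contradiction.

By the claim and parametric transversality, the third property holds on any given compact subset of $\wM\setminus\Sigma$ for an open dense set of small $\beta$. The same is true of the fourth property. Baire's theorem finishes the proof.
\end{proof}

\section{Surgery in a flow box}

\subsection{The box}
The set $Z=f^{-1}(0)\cap\partial T$ is a closed submanifold along which $df\neq0$. Near $Z$, the flow of $\xi/v_0(\xi)$ identifies $\wM$ with the product of a piece of $f^{-1}(0)$ and an interval, with $f$ as the second coordinate.

Take a small regular value $\delta>0$ of $f$. Modify the region $T\cap\{|f|\leq\delta\}$ near $Z$ so that its lateral boundary is $Z\times[-\delta,\delta]$ in this product. For each component $\Sigma_i$ of $\Sigma$, let $\Omega_i$ be the component of the resulting region which contains $\Sigma_i$.

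The $\Omega_i$ are disjoint compact $\tau$-invariant manifolds with corners. The boundary of each consists of
\begin{enumerate}
\item a \emph{bottom} $\{f=-\delta\}$, through which $\xi$ enters,
\item a \emph{top} $\{f=\delta\}$, through which $\xi$ leaves, and
\item a \emph{side}, made of orbit segments running from the bottom to the top.
\end{enumerate}
The boundary is nonempty, and $\tau$ exchanges the top and the bottom. Hence both are nonempty.

\subsection{Replacing the primitive}
Let $u$ be the function of Lemma \ref{model}.

\begin{lemma}\label{surgery}
There is a smooth odd function $h\colon\Omega_i\setminus\Sigma_i\to[-\delta,\delta]$ such that:
\begin{enumerate}
\item $h=u$ near $\Sigma_i$, $h=f$ near $\partial\Omega_i$, and $h^{-1}(\delta)$ is the top;
\item $h$ has finitely many critical points, all nondegenerate, of index different from $0$ and $n$, and with nonzero critical value;
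\item $h^{-1}(c)$ is connected for some regular value $c\in(0,\delta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The involution is free outside $\Sigma_i$. So there is an odd function $h_0$ satisfying the first condition and having $0$ as a regular value. Since $u$ has no critical points, $h_0$ has none in $\{|h_0|\leq\epsilon\}$ for small $\epsilon$. A gradient-like flow tangent to the side gives
\begin{equation}\label{collar}
\{0<h_0\leq\epsilon\}\cong h_0^{-1}(\epsilon)\times(0,\epsilon].
\end{equation}
In particular, $P=\{h_0>0\}$ has finitely many components.

We first make $P$ connected. The interior of $\Omega_i\setminus\Sigma_i$ is connected. Choose in it a finite disjoint union $A$ of embedded arcs, with endpoints in $P$, such that $P\cup A$ is connected. By general position, $A$ is transverse to $h_0^{-1}(0)$ and disjoint from $\tau A$. Here we use $n\geq3$.

Let $\nu(A)$ be a thin regular neighborhood of $A$, and replace $P$ by
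\[
P'=\bigl(P\cup\nu(A)\bigr)\setminus\tau\nu(A),
\]
rounding the corners equivariantly. Removing thin tubes around arcs does not disconnect any component of $P$, again because $n\geq3$. So $P'$ is connected. The regions $P'$ and $\tau P'$ are the two sides of a smooth invariant hypersurface, and nothing has changed near $\Sigma_i\cup\partial\Omega_i$. By a partition of unity, we can choose $h_0$ anew so that its positive set is $P'$. We also choose $\epsilon$ anew.

By \eqref{collar}, the region $W=\{\epsilon\leq h_0\leq\delta\}$ is now a compact connected cobordism. Both of its ends are nonempty, and it is a product along its side. We can therefore cancel the critical points of index $0$ and $n$ and order the remaining ones by index \cite[\S\S4, 8]{Mil}. These operations take place away from the product side. We obtain a Morse function $h$ on $W$ equal to $h_0$ near $\partial W$.

Let $c\in(\epsilon,\delta)$ be a regular value above the critical points of index $1$ and below the others. Then $W$ is obtained from a collar of $h^{-1}(c)$ by attaching handles of index at least $2$ on one side and of index $n-1\geq2$ on the other. Such handles do not change the number of components. Hence $h^{-1}(c)$ is connected.

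Finally, extend $h$ to $\tau W$ by oddness, and set $h=h_0$ on $\{|h_0|\leq\epsilon\}$.
\end{proof}

Define a closed odd form on $\wM\setminus\Sigma$ by
\begin{equation}\label{newform}
v=dh\ \text{ on each }\Omega_i\setminus\Sigma_i,\qquad v=v_0\ \text{ elsewhere}.
\end{equation}
The difference $v-v_0$ is the differential of the odd function $h-f$, extended by zero. So $v$ represents $a$. Its ordinary zeros are nondegenerate and finite in number. In the rest of this section, $\prec$ refers to $v$.

\subsection{Crossing the box}
\begin{lemma}\label{cross}
\begin{enumerate}
\item For every regular point $x\in\Omega_i$, there are a bottom point $b$ and a top point $y$ of $\Omega_i$ with $b\preceq x\preceq y$. The paths can be taken in $\Omega_i$.
\item We have $b\prec y$ for every bottom point $b$ and every top point $y$ of $\Omega_i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose first that $h(x)>0$. Use a gradient-like field for $h$ on $\{h>0\}$, tangent to the side. There are no critical points of index $0$ or $n$, so the stable and unstable manifolds have measure zero. Unless $x$ is already on the top, a short positive step leads to a trajectory which reaches the top. In the same way, $x$ is preceded by a point in some component $Q$ of $\{0<h<\epsilon\}$.

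We claim that $\overline Q$ contains a regular point with $h=0$. By \eqref{collar}, it contains either such a point or a point of $\Sigma_i$. In the second case, take a small invariant ball around that point and remove $\Sigma_i$. The resulting set is connected, lies in $\{|h|<\epsilon\}$, and meets $Q$. It is not contained in $Q$, because $h$ is odd. So it contains a frontier point of $Q$, which proves the claim.

This regular point precedes points of $Q$ with arbitrarily small value of $h$. The levels of $Q$ are connected by \eqref{collar}, so it precedes $x$ by Lemma \ref{slide}.

Thus every regular point with $h>0$ is followed by a top point and preceded by a regular point with $h=0$. Applying $\tau$ gives the reversed statements for $h<0$. A regular point with $h=0$ is preceded by regular points with $h<0$ and followed by regular points with $h>0$. The first assertion follows.

By the first assertion, there are positive paths crossing $\Omega_i$ from bottom to top, one starting at $b$ and one ending at $y$. Both meet the connected regular level $h^{-1}(c)$. Lemma \ref{slide} gives $b\prec y$.
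\end{proof}

\subsection{Closing the paths}
\begin{proposition}\label{loops}
Every regular point of $v$ lies on a positive loop.
\end{proposition}
\begin{proof}
Consider a nonconstant orbit segment of $\xi$ whose endpoints $p,p'$ lie outside the interiors of the boxes. Outside the boxes, it is positive for $v$. It crosses them finitely many times, always from bottom to top. By Lemma \ref{cross}, each crossing can be replaced by a positive path with the same endpoints. Hence $p\prec p'$.

By the Poincar\'e recurrence theorem, recurrent points of $\xi$ are dense. Let $x$ be a regular point outside the boxes, and take a small product neighborhood of $x$ for the flow. There is an orbit segment which starts in this neighborhood above the level of $x$ and ends in it below the level of $x$. So $x\prec x$.

Let $y$ be a top point of $\Omega_i$. By Lemma \ref{slide}, we may move it into the interior of the top. A recurrent orbit leaving $\Omega_i$ near $y$ enters $\Omega_i$ again, necessarily through the bottom. So every top point precedes some bottom point. By symmetry, every bottom point is preceded by some top point.

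Now let $x\in\Omega_i$ be regular, and choose $b\preceq x\preceq y$ as in Lemma \ref{cross}. Choose a bottom point $b'$ with $y\prec b'$ and a top point $y'$ with $y'\prec b$. Then
\[
x\preceq y\prec b'\prec y'\prec b\preceq x.\qedhere
\]
\end{proof}

\section{The proof of the main theorem}

\subsection{The general case}
\begin{proof}[Proof of Theorem \ref{main}]
The condition $a\neq0$ is necessary by Lemma \ref{necessary}. The leading term of a nondegenerate form is a nowhere vanishing section of $E$. So the conditions in both assertions are necessary.

Let $a\neq0$, and let $v$ be the form \eqref{newform}. Let $C\subset M$ be the union of $\Sigma$ and the ordinary zeros. Near $\Sigma$, take the metric of Section 5.

By Proposition \ref{loops}, no ordinary zero is a local extremum of a primitive. So each has index $j$ with $0<j<n$. By the Morse lemma, there are coordinates around it in which
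\begin{equation}\label{morse}
v=dq,\qquad q=-\frac{x_1^2+\dots+x_j^2}{j}+\frac{x_{j+1}^2+\dots+x_n^2}{n-j}.
\end{equation}
Take the Euclidean metric in these coordinates. Then $q$ is harmonic.

We have now defined a metric $g_C$ near $C$ for which $*v$ is closed. By Lemma \ref{odd} and the Poincar\'e lemma, $*v$ has an $\cI$-valued primitive there. Multiplying this primitive by a cutoff function and differentiating, we obtain the form $\psi_0$ required in Proposition \ref{calabi}. The other assumption of that proposition is Proposition \ref{loops}.

Hence $v$ is harmonic for a metric on $M$ which equals $g_C$ near $C$. Near $\Sigma$ we have $v=du$. By Lemma \ref{model}, $v$ is a $\bZ/2$-harmonic $1$-form, and it can be taken nondegenerate if $E$ has a nowhere vanishing section.
\end{proof}

\subsection{Example: Links}
\begin{proof}[Proof of Corollary \ref{links}]
The meridians generate the first homology of a link complement in $S^3$, so $\cI$ is determined by the link. Since $H^1(S^3;\bR)=0$, all of $H^1(\wM;\bR)$ is odd. The determinant of the link is the order of $H_1(\wM;\bZ)$ if this group is finite, and is zero otherwise. Now apply Lemma \ref{odd} and Theorem \ref{main}.
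\end{proof}

\subsection{Example: Spheres}\label{spheres}
Let $\Sigma\subset S^n$ consist of two unknotted and unlinked $(n-2)$-spheres. The branched double cover is $S^1\times S^{n-1}$, and its first cohomology is odd. We have $L^{\otimes2}\cong N$ as complex line bundles, $N$ is trivial, and $H^2(\Sigma;\bZ)$ has no torsion. So $L$ and $E$ are trivial. Thus, for every $n\geq3$, some metric on $S^n$ carries a nondegenerate $\bZ/2$-harmonic $1$-form.

\section{Localization in a ball}
\begin{proof}[Proof of Theorem \ref{ball}]
Take $g_0$-normal coordinates $x$ at a point $p\in D$. Solving $\Delta G=c\,\partial_{x_1}\delta_p$ with a suitable constant $c$, we obtain a harmonic function on $M\setminus\{p\}$. The standard expansion of the Green function gives
\[
G=\frac{x_1}{|x|^n}+o(|x|^{1-n}),\qquad dG=d\Bigl(\frac{x_1}{|x|^n}\Bigr)+o(|x|^{-n}).
\]
The map $y=x/|x|^n$ identifies a punctured neighborhood of $p$ with a neighborhood of infinity in $\bR^n$. There $dG=dy_1+o(1)$. So we may replace the coordinate $y_1$ by $G$ near infinity.

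Let $v$ be the form on $S^n$ constructed in Section \ref{spheres}. At a regular point, choose coordinates $y$ on a ball $\{|y|<2\rho\}$ in which $v=dy_1$.

Multiply $G$, and the coordinates $y$ on $M$, by a small positive constant. Then the region $\{|y|\geq\rho/2\}$ of $M$ is defined and lies in $D$. Glue $S^n\setminus\{|y|\leq\rho/2\}$ to $M\setminus(\{p\}\cup\{|y|\geq2\rho\})$ by identifying the coordinates on the shell $\{\rho/2<|y|<2\rho\}$. The result is $M\#S^n$. We identify it with $M$ by a diffeomorphism which is the identity outside $D$. The forms $v$ and $dG$ glue to a closed form $v'$.

Let $C$ be the union of the branch locus, the ordinary zeros of $v$, and the part of $M$ which has replaced the closed ball $\{|y|\leq\rho\}$. Use $g_0$ near the last piece and the metrics of Section 8 near the others. The flux of $*dG$ through $\{|y|=\rho\}$ is zero by Stokes' theorem. So $*dG$ is exact on the shell and can be cut off there. This gives the first assumption of Proposition \ref{calabi}.

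For the second, take a regular point of $v$ outside $\{|y|\leq\rho\}$ and a positive loop through it. Choose $\rho'\in(\rho,2\rho)$ such that the point also lies outside $\{|y|\leq\rho'\}$. Only finitely many passages of the loop through the lifts of the larger ball meet the lifts of the smaller one. Since $n\geq3$, the levels of $y_1$ in $\{\rho<|y|<\rho'\}$ are connected. By Lemma \ref{slide}, these passages can be diverted through this shell.

Proposition \ref{calabi} now makes $v'$ harmonic for a metric which equals $g_0$ outside $D$.
\end{proof}

\section{Removing ordinary zeros}
In this section $n=3$.

\subsection{A Euclidean model}
The double cover of $\bR^3$ branched along the unit circle in $\{x_3=0\}$ has oblate spheroidal coordinates
\[
x_1+ix_2=\sqrt{(1+s^2)(1-t^2)}\,e^{i\varphi},\qquad x_3=st,\qquad s\in\bR,\quad |t|\leq1.
\]
The deck involution is $(s,t)\mapsto(-s,-t)$. Set
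\[
A(s)=(3s^2+1)\arctan s+3s,\qquad U=\frac{3t^2-1}{2}A(s)+2\arctan s,
\]
and let $q=x_3^2-(x_1^2+x_2^2)/2$.

\begin{lemma}\label{euclid}
The function $U$ is odd and harmonic. The form $dU$ is nondegenerate along the circle and has no ordinary zeros. On the sheet $s>0$, we have $U=\frac{3\pi}{2}q+O(1)$ at infinity.
\end{lemma}
\begin{proof}
For functions independent of $\varphi$, the Laplace equation is
\[
\partial_s\bigl((1+s^2)\partial_sU\bigr)+\partial_t\bigl((1-t^2)\partial_tU\bigr)=0.
\]
It holds because $((1+s^2)A')'=6A$.

Put $w=s+it$. The complex normal coordinate of the circle is $w^2/2+O(|w|^4)$, and $U=-2\,\mathrm{Re}(w^3)+O(|w|^5)$. This gives nondegeneracy.

We have $\partial_tU=3tA(s)$. So an ordinary zero must have $s=0$ or $t=0$, or lie on the axis $t=\pm1$. Note that $A'(0)=4$ and $A'(s)>4$ for $s\neq0$. In the three cases, $\partial_sU$ equals
\[
6t^2,\qquad -\frac{A'(s)}{2}+\frac{2}{1+s^2},\qquad A'(s)+\frac{2}{1+s^2},
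\]
respectively. None of these vanishes away from $s=t=0$.

Finally, $A(s)=\frac\pi2(3s^2+1)+O(s^{-3})$ as $s\to+\infty$, and $(3s^2+1)(3t^2-1)/2=3q+1$.
\end{proof}

\subsection{Gluing}
\begin{proof}[Proof of Theorem \ref{nozero}]
Take the nondegenerate form $v$ of Section 8. By \eqref{morse}, each ordinary zero $p$ has a Euclidean ball $\{|x|<3\rho\}$ on which $v=dq$, for a suitable trivialization of $\cI$. We take these balls small and disjoint. The harmonic functions
\[
U_\epsilon(x)=\frac{2\epsilon^2}{3\pi}\,U(x/\epsilon),
\]
taken on the sheet $s>0$, converge to $q$ in $C^\infty$ near the shell $\{\rho\leq|x|\leq2\rho\}$.

Replace $v$ by $dU_\epsilon$ on $\{|x|\leq\rho\}$, and interpolate the primitives on the shell. For small $\epsilon$, we obtain a closed two-valued form $v_\epsilon$ without ordinary zeros. It has one new unknotted branch circle in each ball.

It remains to glue the $2$-forms. The flux $c_\epsilon$ of $*dU_\epsilon$ through the shell tends to zero, but need not vanish. Join the two lifts of $p$ by an arc in $\wM$ which avoids $\Sigma$ and the other balls. A multiple of the odd part of a Thom form of this arc is a closed $\cI$-valued $2$-form $\theta_p$ on $M\setminus(\Sigma\cup\{p\})$ with flux $1$ around $p$. It vanishes near $\Sigma$ and on the other balls.

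On each shell, the forms $*v+c_\epsilon\sum_p\theta_p$ and $*dU_\epsilon$ have the same flux, and their difference tends to zero. So the difference has a primitive which tends to zero. Cutting off this primitive glues the two forms to a closed form $\psi_\epsilon$.

The pair $(v_\epsilon,\psi_\epsilon)$ equals $(dU_\epsilon,*dU_\epsilon)$ on the inner balls. Outside them, it differs from $(v,*v)$ by a small amount, on a fixed compact set where $v\neq0$. Hence $v_\epsilon\wedge\psi_\epsilon>0$ away from the branch locus. Lemma \ref{metric} provides the metric.
\end{proof}

\section{Relation to harmonic maps to trees}
A $\bZ/2$-harmonic $1$-form $v$ defines a pseudo-distance on the universal cover of $M$, namely the infimum of $\int|v(\gamma')|$ over paths $\gamma$. For a quadratic differential on a closed surface, every transverse arc attains this infimum, and the projection to the resulting tree is a nonconstant harmonic map. On a closed simply connected manifold, the maximum principle forbids such a map.

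For our forms on spheres, the first step fails. Proposition \ref{loops} gives a closed transverse path through every regular point. Such a path has positive transverse measure, while the distance between its endpoints is zero. By Theorem \ref{nozero}, requiring nondegeneracy and the absence of ordinary zeros does not restore nonexistence. So a nonexistence theorem for simply connected manifolds needs a further assumption on the foliation or on the metric.

\end{document}
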